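\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\HP}{{\mathsf H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\Act}{{\rm Act}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\trho}{{\tilde\rho}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Anomalies classify finite symmetries of quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
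We prove that the 't Hooft anomaly is a complete invariant of a finite group $G$ acting on a quantum spin system by quantum cellular automata, in any number $d$ of spatial dimensions. Up to on-site ancillas and conjugation by finite-depth circuits, such actions form a group isomorphic to the reduced degree-$(d+1)$ cohomology of $BG$ with coefficients in the QCA spectrum. In two dimensions this group is $H^2(G,\QQ_+)\times H^4(G,U(1))$, and an action is on-siteable if and only if its two known anomaly indices vanish. Ancillas of bounded dimension suffice for actions by circuits in two dimensions and for periodic actions in every dimension. The main tool is a simplicial group of automata controlled by a classical field.
\end{abstract}

\tableofcontents

\section{Introduction}

An 't Hooft anomaly is defined as an obstruction, but the intuition behind it is stronger. One expects a symmetry without anomalies to be as good as an on-site one, and two symmetries with the same anomaly to differ by a local change of variables. For quantum lattice systems this expectation is a precise statement. A symmetry is a homomorphism from a group $G$ to the group of quantum cellular automata (QCAs), a change of variables is a finite-depth circuit, and one may add ancillas on which $G$ acts on-site.

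For finite groups acting on spin chains the expectation is correct: the Else--Nayak index in $H^3(G,U(1))$ \cite{EN} is a complete invariant \cite{SS,Bols}. In two dimensions there is an index in $H^2(G,\QQ_+)$ \cite{SZJL,TLE} and an index in $H^4(G,U(1))$, constructed by Kapustin and Xu \cite{KX} and by Kawagoe and Shirley \cite{KS}. These authors show that the indices obstruct on-siteability. Kapustin and Xu later proved that the two indices exhaust an anomaly defined by covers of the plane \cite{KX2}. In general dimension, Czajka, Geiko and Thorngren \cite{CGT} and Ji and Yang \cite{JY1,JY2} attach to an action a map from $BG$ to a space of QCAs, and show that it is null-homotopic for on-siteable actions; see also \cite{Ludewig}.

To go in the opposite direction one has to build a circuit out of a homotopy. Ji and Yang prove a converse for actions which are already on-site but projective \cite{JY2}. Kawagoe and Shirley conjectured that the 2d indices are complete, and that in $d$ dimensions the whole obstruction is a generalized cohomology class \cite{KS}. Tu, Long and Else conjectured that two actions of a finite group are stably conjugate whenever there is a symmetric interface, or blend, between them \cite{TLE}. Xue \cite{Xue} also studies the classification of finite symmetries, under an equivalence defined by a cochain-valued ancilla, neutral ancillas and a circuit, which is close to condition (ii) of Theorem \ref{thm:main} below. We have seen only part of that work. Our proofs do not use it, and we claim no priority for statements which overlap with it.

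In this paper we prove these conjectures. Let $\Act_d(G)$ be the set of stable conjugacy classes of actions of a finite group $G$ on $\ZZ^d$. We show that for all $d\geq 1$ the class of Ji and Yang is an isomorphism
$$
\Act_d(G)\cong\widetilde{\mathbf{QCA}}{}^{d+1}(BG).
$$
Thus every anomaly is realized, and actions with the same anomaly are conjugate. It is enough to add one regular representation per site, together with inert ancillas. For $d=2$ the obstructions of \cite{KX} become a classification. As in \cite{TLE,JY1}, local dimensions in the general theorem are finite but need not be bounded. We prove separately that bounded ancillas suffice for circuits in two dimensions and for periodic actions in all dimensions.

The idea is as follows. Regular ancillas carry a $G$-valued field $s$, and to disentangle an action $\alpha$ one should apply $\alpha(g)^{-1}$ in the domains where $s=g$. This is the mechanism of the one-dimensional proofs \cite{SS,Bols}. In higher dimensions one needs compatible prescriptions on domain walls and on all their junctions, much as in decorated domain wall constructions \cite{CLV}. We organize them into a simplicial group $\cQ$, whose $n$-simplices are QCAs controlled by a field with $n+1$ values. A homotopy between two maps $BG\to B\cQ$ then consists of exactly the pieces from which a conjugating QCA can be glued. Our computation of the homotopy groups of $\cQ$ adapts the Eilenberg swindle used in \cite{JY1}, and the use of blends as paths comes from \cite{CGT}.

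The paper is organized as follows. Section 2 fixes conventions and defines controlled QCAs. Section 3 computes the homotopy groups of $\cQ$, and Section 4 contains the gluing construction. The classification is proved in Section 5 and made explicit for $d=2$ in Section 6. Section 7 bounds the ancillas, and Section 8 lists what remains open.

\section{QCAs and circuits}

\subsection{Actions and their equivalences}

Throughout, $G$ is a finite group. We use the sup metric on $\ZZ^d$, write $F^{+r}$ for the $r$-thickening of a set $F$, and put $\HP_\pm=\{\pm x_d\geq 0\}$.

To keep track of ancillas, we place at every site the same infinite sequence of qudits, in which each dimension occurs infinitely often. A \emph{spin system} is a choice of finitely many of them at each site. We identify it with its algebra $A$ of local observables, and write $A_F$ for the part supported on $F$. It is \emph{bounded} if, for some $K$, it uses only the first $K$ qudits at each site. Qudits not yet in use are called fresh.

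A QCA of range $r$ is a $*$-automorphism of a spin system which maps $A_x$ into $A_{x^{+r}}$ for all $x$. Its inverse also has range $r$. We extend QCAs by the identity to all other qudits, so that they form one group $Q=Q^{(d)}$. A QCA is \emph{supported} on $Y$ if it fixes all observables outside $Y$, and \emph{localized} on $Y$ if it is supported on a thickening of $Y$. The QCAs localized on $\HP_\pm$ form normal subgroups $Q_\pm$, and we put $Q_\partial=Q_+\cap Q_-$.

A layer is a conjugation by unitary gates of bounded diameter acting on disjoint sets of qudits of a spin system. A circuit is a finite product of layers. Conjugating a layer by a QCA gives commuting gates of bounded diameter, which can be arranged in finitely many layers. So circuits form a normal subgroup $Q^c$. If $S$ is the layer which swaps $A$ with a fresh copy, then
\begin{equation}\label{eq:swap}
\theta\otimes\theta^{-1}=\theta S\theta^{-1}S
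\end{equation}
is a circuit for every QCA $\theta$ of $A$. It follows that $C_d=Q/Q^c$ is abelian; cf.\ \cite{FHH}. Clearly $C_0=0$. The GNVW index gives $C_1\cong\QQ_+$, and a 1d QCA of range $r$ and index $1$ is a two-layer circuit on the same spin system with gates of diameter $O(r)$ \cite{GNVW}. Also $C_2=0$ \cite{FH,Haah}.

An \emph{action} is a homomorphism $\alpha:G\to Q$. It is \emph{on-site} if it comes from a unitary representation at each site. We write $\lambda$ for the on-site action with the left regular representation $\CC[G]$ at every site. Two actions are \emph{stably conjugate} if they become conjugate in $Q$ after stacking each with an on-site action. The classes form a monoid $\Act_d(G)$ under stacking, and an action in the neutral class is called \emph{on-siteable}.

A \emph{blend} from $\alpha$ to $\beta$ is an action which agrees with $\alpha$ modulo $Q_+$ and with $\beta$ modulo $Q_-$. Two actions are \emph{blend equivalent} if such a blend exists after stacking each with an on-site action. In \cite{KX} on-siteability is defined by the existence of truncations to half-planes which are homomorphisms. Such a truncation is a blend with the trivial action, so by Theorem \ref{thm:main} the two definitions agree once ancillas are allowed.

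\subsection{Controlled QCAs}

Let $\Sigma=\prod_x S_x$ be a product of nonempty finite sets. Attach to each site an additional Hilbert space $\CC[S_x]$, called its control, and let $M_\Sigma$ be the algebra of local observables of the controls. A \emph{$\Sigma$-controlled QCA} is a QCA $\Phi$ of $A\otimes M_\Sigma$, for some spin system $A$, which fixes every diagonal element of $M_\Sigma$. Such QCAs form a group $\cQ(\Sigma)$. When all $S_x$ equal $S$ we write $\cQ(S)$.

An element of $A\otimes M_\Sigma$ is a matrix with entries in $A$, indexed by pairs $s,s'\in\Sigma$ which differ at finitely many sites. A controlled QCA acts on it entry by entry, through linear maps $\Phi_{s,s'}:A\to A$. Indeed, suppose $\Phi$ has range $r$, the configurations $s,s'$ agree outside a finite set $F$, and $a\in A_F$. Since $\Phi$ fixes the diagonal projections,
$$
\Phi\bigl(a\otimes|s_F\ra\la s'_F|\bigr)=\sum_t b_t\otimes|s_F\,t\ra\la s'_F\,t|,
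$$
where $t$ runs over configurations on $F^{+r}\setminus F$. We let $\Phi_{s,s'}(a)=b_t$, with $t$ the restriction of $s$. Multiplying by diagonal projections shows that this does not depend on $F$. These maps satisfy
\begin{equation}\label{eq:mult}
\Phi_{s,s'}(a)\,\Phi_{s',s''}(b)=\Phi_{s,s''}(ab),\qquad \Phi_{s,s'}(a)^*=\Phi_{s',s}(a^*),
\end{equation}
and the locality condition
\begin{itemize}
\item[(L)] for $F,s,s',a$ as above, $\Phi_{s,s'}(a)$ lies in $A_{F^{+r}}$ and depends on $s,s'$ only through their restrictions to $F^{+r}$.
\end{itemize}
Conversely, a family with these properties which has an inverse family of the same kind defines a controlled QCA. The group law is $(\Phi\Psi)_{s,s'}=\Phi_{s,s'}\circ\Psi_{s,s'}$. Controlled QCAs on disjoint sets of qudits commute, even though they share the controls.

Call a map $f:\Sigma'\to\Sigma$ \emph{local} if, for some $\ell$, each $f(s)_x$ depends only on the restriction of $s$ to $x^{+\ell}$. Then
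$$
(f^*\Phi)_{s,s'}=\Phi_{f(s),f(s')}
$$
defines a homomorphism $f^*:\cQ(\Sigma)\to\cQ(\Sigma')$, which increases ranges by at most $2\ell$. In particular $S\mapsto\cQ(S)$ is a contravariant functor on nonempty finite sets. Its values on the ordered sets $[n]=\{0,\ldots,n\}$ form a simplicial group $\cQ=\cQ^{(d)}$, whose group of vertices is $Q$.

Supports of controlled QCAs are understood to include the controls. As before, we get normal simplicial subgroups $\cQ_\pm$ and $\cQ_\partial=\cQ_+\cap\cQ_-$. The identity component of $\cQ$ will be denoted $\cQ^c$.

\section{The space of controlled QCAs}

We use the basic theory of simplicial groups and principal fibrations \cite{May}. In particular, elements of $\pi_n$ are represented by \emph{spheres}, that is, $n$-simplices all of whose faces are $1$, and the group law is induced by multiplication of spheres.

Two kinds of deformation will be needed. The first moves qudits. Given a layer, let each gate be applied or not according to the value of one control in its support. This is an edge from $1$ to the layer, so every circuit $\theta$ is the endpoint of an edge $e$ starting at $1$. For an $n$-simplex $\Phi$ and a monotone map $\epsilon:[n]\to[1]$, the formula $(\epsilon^*e)\,\Phi\,(\epsilon^*e)^{-1}$ defines a homotopy from the identity of $\cQ$ to conjugation by $\theta$.

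The second moves controls. Let $\phi:\ZZ^d\to\ZZ^d$ displace points by a bounded distance, and let $\phi_\sharp\Phi$ be the pullback of $\Phi$ along $s\mapsto s\circ\phi$. We call $\phi_\sharp$ a \emph{rewiring}. It is homotopic to the identity: to $(\Phi,\epsilon)$ assign the pullback of $\Phi$ along the local map which replaces $s_x$ by $s_{\phi(x)}$ at those sites where $\epsilon(s_x)=1$. Both homotopies fix $1$ and preserve $\cQ_\pm$.

For example, splitting the sequence of qudits at each site into two copies of itself gives a stacking homomorphism $\otimes:\cQ\times\cQ\to\cQ$. On finitely many simplices, its restriction to either factor is conjugation by a layer of on-site gates. Hence $\otimes$ induces addition on homotopy groups.

\begin{lemma}\label{lem:slab}
Let $Y$ be a slab $a\leq x_d\leq b$. The subgroup of $\cQ$ supported on a hyperplane $x_d=c$ in $Y$ is weakly equivalent, by inclusion, to the subgroup supported on $Y$. The resulting identification of the homotopy groups of the latter with $\pi_*\cQ^{(d-1)}$ does not depend on $c$. In particular $\cQ_\partial\simeq\cQ^{(d-1)}$.
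\end{lemma}

\begin{proof}
Finitely many simplices supported on $Y$ live on a common spin system in $Y$. Swap each of its qudits lying off the hyperplane with a fresh qudit at its projection to the hyperplane. Then rewire along the projection of $Y$. The two homotopies deform the simplices into the smaller subgroup, stay supported on $Y$, and do not move the simplices which were already supported on the hyperplane. This proves the first claim. A sphere supported on another hyperplane is deformed to its translate, up to an on-site relabeling of qudits, which proves the second. Finally, $\cQ_\partial$ is the union over all slabs.
\end{proof}

\begin{lemma}\label{lem:swindle}
The simplicial groups $\cQ_\pm$ are contractible. Every element of $Q_\pm$ is a circuit, and the discrete groups $Q_\pm$ are acyclic.
\end{lemma}

\begin{proof}
Fix a spin system $A$ in a half-space $x_d\geq -b$, and let $\Phi$ be a controlled QCA of $A$ supported there. Let $A^{(0)}=A$, and for $k\geq1$ let $A^{(k)}$ be a copy of $A$ on fresh qudits, translated by $k$ units along the last axis. Let $\Phi^{(k)}$ be the translate of $\Phi$ acting on $A^{(k)}$. Each site meets the supports of finitely many $\Phi^{(k)}$. Therefore
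$$
\Psi=\prod_{k\geq0}\Phi^{(k)},\qquad \Psi'=\prod_{k\geq1}\Phi^{(k)}
$$
are controlled QCAs with the same range as $\Phi$, and they depend on $\Phi$ homomorphically. Let $u\in Q_+$ be a circuit which carries each $A^{(k)}$ to $A^{(k+1)}$ by two layers of swaps through fresh qudits. If $\phi$ is the unit translation, then
$$
\Psi=\Phi\Psi',\qquad \Psi'=u\,(\phi_\sharp\Psi)\,u^{-1}.
$$
If $\Phi$ is a sphere, so are $\Psi$ and $\Psi'$, and the last two have the same class in $\pi_n\cQ_+$. Hence the class of $\Phi$ is trivial.

For vertices these equations read $\Phi=u^{-1}\Psi'u\Psi'^{-1}$, so $\Phi$ is a circuit. Moreover, $u$ is independent of $\Phi$, and any finitely generated subgroup of $Q_+$ lives on some $A$ as above. A group is called binate if for each finitely generated subgroup $H$ there are an element $v$ and a homomorphism $\psi$ from $H$ to the group with $h=[v,\psi(h)]$ for all $h\in H$. Thus $Q_+$ is binate, and binate groups are acyclic \cite{Berrick}. The other half-space is treated in the same way.
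\end{proof}

A useful feature of controlled QCAs is that they are easy to truncate. Suppose $\Phi\in\cQ([n])$ has range $r$ and its zeroth vertex is $1$. Let $\Phi_Y$ be its pullback along the map which sets $s$ equal to $0$ outside $Y$. By (L),
\begin{equation}\label{eq:trunc}
\Phi_Y\text{ is supported on }Y^{+r},\qquad \Phi_Y^{-1}\Phi\text{ is supported on }(\ZZ^d\setminus Y)^{+r}.
\end{equation}

\begin{proposition}\label{prop:pi}
For $d\geq1$ one has $\cQ^c=\cQ_+\cQ_-$ and $\cQ^c\simeq B\cQ^{(d-1)}$. Thus the $\cQ^{(d)}$ form an $\Omega$-spectrum. Their homotopy groups are
$$
\pi_k\cQ^{(d)}=\begin{cases}C_{d-k},&0\leq k\leq d,\\ U(1),&k=d+1,\\ 0,&k>d+1.\end{cases}
$$
\end{proposition}

\begin{proof}
By (\ref{eq:trunc}), a simplex whose zeroth vertex is $1$ lies in $\cQ_+\cQ_-$. Applying this to edges, we see that all vertices of $\cQ^c$ lie in $Q_+Q_-$. Dividing an arbitrary simplex of $\cQ^c$ by its zeroth vertex, we get $\cQ^c\subset\cQ_+\cQ_-$. The opposite inclusion holds because $\cQ_\pm$ are connected. By Lemma \ref{lem:swindle} the vertices of $\cQ^c$ are circuits, and all circuits lie in $\cQ^c$. Hence $\pi_0\cQ=C_d$.

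Now
\begin{equation}\label{eq:MV}
\cQ_\partial\longrightarrow\cQ_+\times\cQ_-\longrightarrow\cQ^c,\qquad(\Phi_+,\Phi_-)\mapsto\Phi_+\Phi_-^{-1},
\end{equation}
is a principal fibration with contractible total space. So $\cQ^c\simeq B\cQ_\partial\simeq B\cQ^{(d-1)}$.

It remains to treat $d=0$. Let $U$ be the discrete group of unitary observables at one site. Then $\cQ([n])=U^{n+1}/U(1)$. So $\cQ^{(0)}$ is the quotient of the contractible simplicial group $EU$ by the constant central subgroup $U(1)$, and is a $K(U(1),1)$.
\end{proof}

\section{Gluing controlled QCAs}

Let $EG$ be the contractible simplicial set whose $n$-simplices are the lists $\vec h=(h_0,\ldots,h_n)$ of elements of $G$. The simplicial maps $w:EG\to\cQ$ form a group, on which $G$ acts by ${}^gw(\vec h)=w(g^{-1}\vec h)$. Similarly $G$ acts on $\cQ(G)$, by
$$
({}^g\Phi)_{s,s'}=\Phi_{g^{-1}s,\,g^{-1}s'},\qquad\text{that is,}\qquad {}^g\Phi=\lambda(g)\Phi\lambda(g)^{-1},
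$$
where $\lambda$ acts on the controls. An element $\Phi\in\cQ(G)$ gives a simplicial map $\vec h\mapsto\vec h^*\Phi$. The next lemma goes the other way.

\begin{lemma}\label{lem:glue}
Given finitely many simplicial maps $w:EG\to\cQ$, one can assign to them elements $\Gamma w\in\cQ(G)$ so that
$$
\Gamma(ww')=\Gamma w\,\Gamma w',\qquad \Gamma({}^gw)={}^g\Gamma w
$$
whenever the maps involved are among the given ones, and so that $\Gamma w=\theta$ if $w$ is constant with value $\theta\in Q$. The construction adds no qudits, and uses $w$ only on a skeleton whose dimension depends on $d$ and $|G|$.
\end{lemma}

\begin{proof}
Put $N=\max(|G|,d+3)$. We use only simplices with at most $(2^d+1)N$ vertices. There are finitely many of them, so the values of the given maps on them live on one spin system and have a common range $r$. Partition $\ZZ^d$ into cubical cells of side $L>6r$, and color the cells with $2^d$ ordered colors according to the parities of their coordinates. A ball of radius $3r$ meets at most one cell of each color.

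\emph{Step 1: one list per cell.} Suppose we are given, for each cell $C$, a nonempty ordered set $T_C$ with at most $N$ elements and a list $\sigma_C:T_C\to G$. Let $\Sigma$ be the set of configurations $t$ such that $t_x\in T_C$ for $x\in C$. We construct $w\la\sigma\ra\in\cQ(\Sigma)$.

Let $\cC$ be a set of cells with distinct colors. Concatenating their lists in the order of the colors gives a simplex of $EG$ with vertex set $T_\cC=\bigsqcup_{C\in\cC}T_C$. The value of $w$ on it lies in $\cQ(T_\cC)$. A configuration $t\in\Sigma$ takes values in $T_\cC$ on the cells of $\cC$, and we replace it by a fixed element of $T_\cC$ elsewhere. Pulling back along this map gives $\Theta_\cC\in\cQ(\Sigma)$, of range $r$.

Suppose the cells of $\cC$ cover $x^{+r}$. Since $w$ commutes with face maps, (L) shows that the restriction of $\Theta_\cC$ to the observables at $x$, controls included, is independent of $\cC$. Define $w\la\sigma\ra$ at $x$ to be this restriction. If $\cC$ consists of the cells meeting $x^{+3r}$, then $w\la\sigma\ra$ agrees with the single automorphism $\Theta_\cC$ at all sites of $x^{+2r}$. Hence the images of distinct sites commute, and $w\la\sigma\ra$ extends to a $*$-homomorphism of range $r$. It is onto, since $\Theta_\cC^{-1}$ maps the observables at $x$ into $x^{+r}$. So it is a controlled QCA.

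The same local comparison gives
\begin{equation}\label{eq:hom}
(ww')\la\sigma\ra=w\la\sigma\ra\,w'\la\sigma\ra,\qquad({}^gw)\la\sigma\ra=w\la g^{-1}\sigma\ra .
\end{equation}
If $f_C:T'_C\to T_C$ are monotone maps, their concatenations are monotone too. Since $w$ is simplicial,
\begin{equation}\label{eq:nat}
w\la\sigma\circ f\ra=f^*\,w\la\sigma\ra .
\end{equation}

\emph{Step 2: independence of the ordering.} We claim that if $t,t'$ are constant on each cell, then $\Phi_{t,t'}$, for $\Phi=w\la\sigma\ra$, depends only on the $G$-valued functions $\sigma t$ and $\sigma t'$ on the set of cells.

For $t=t'$ this follows from (\ref{eq:nat}) with all $T'_C$ equal to a point. In general, (\ref{eq:mult}) gives $\Phi_{t,t'}(a)=\Phi_{t,t'}(1)\Phi_{t',t'}(a)$. It also expresses $\Phi_{t,t'}(1)$ as a product of unitaries, obtained by changing the cells one at a time in a fixed order. So consider a change in one cell $C$. By (\ref{eq:nat}) we may shrink the lists of all other cells to single elements, which we hold fixed.

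Let $v(g,h)$ be the unitary $\Phi_{t,t'}(1)$ obtained when $\sigma_C=(g,h)$, $t_C=0$ and $t'_C=1$. Now let $\sigma_C$ be any list, and put $g=\sigma_C(t_C)$ and $h=\sigma_C(t'_C)$. By (\ref{eq:nat}), $\Phi_{t,t'}(1)$ equals $v(g,h)$ if $t_C\leq t'_C$, and $v(h,g)^{-1}$ otherwise. In particular $v(g,g)=1$. Applying (\ref{eq:mult}) to the list $(g,h,g)$ gives
$$
v(g,h)\,v(h,g)=v(g,g)=1 .
$$
So the unitary is $v(g,h)$ in both cases, and the claim follows.

\emph{Step 3: the definition.} Let $\phi$ send each cell to one of its corners. Order $G$ arbitrarily, let every $\sigma_C$ be the identity map of $G$, and put
$$
\Gamma w=\phi_\sharp\,w\la{\rm id}\ra\in\cQ(G).
$$
The configurations $t\circ\phi$ are constant on cells. So Step 2 gives, for any system of lists,
\begin{equation}\label{eq:Gamma}
\phi_\sharp\,w\la\sigma\ra=\sigma^*\,\Gamma w .
\end{equation}
By (\ref{eq:hom}), $\Gamma$ is multiplicative. By (\ref{eq:hom}) and (\ref{eq:Gamma}) with all $\sigma_C$ equal to left multiplication by $g^{-1}$, it is equivariant. If $w$ is constant with value $\theta$, every $\Theta_\cC$ equals $\theta$, so $\Gamma w=\theta$.
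\end{proof}

Step 1 works without change if we merge all cubes in $\HP_+$ into a single cell with a new color. We denote the result for this partition by $w\la\sigma\ra'$.

\section{The classification of finite symmetries}

\subsection{The anomaly}

In this section $d\geq1$. The \emph{anomaly} of an action $\alpha$ is the homotopy class $[\alpha]$ of the composite
$$
BG\longrightarrow BQ\longrightarrow B\cQ .
$$
By Proposition \ref{prop:pi}, $B\cQ$ is a connected H-space. So free and based homotopy classes of maps to it coincide.

Homotopy classes of maps $BG\to B\cQ$ correspond to isomorphism classes of principal $\cQ$-bundles over $BG=EG/G$. The pullback of such a bundle to $EG$ is trivial. Hence the bundle is described by a \emph{cocycle}, that is, by simplicial maps $c(g):EG\to\cQ$ with
$$
c(gh)=c(g)\,{}^gc(h).
$$
An isomorphism between the bundles of $c$ and $c'$ is a simplicial map $w:EG\to\cQ$ with $c'(g)=w\,c(g)\,{}^gw^{-1}$. An action is a cocycle whose values are constant maps.

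Since $\cQ_\pm$ are contractible, the maps $B\cQ\to B(\cQ/\cQ_\pm)$ are weak equivalences. We will use this in the following form.
\begin{itemize}
\item[(B)] Two cocycles which agree modulo $\cQ_+$, or modulo $\cQ_-$, define homotopic maps to $B\cQ$. The same holds for cocycles defined only on a skeleton of $EG$.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $\alpha,\beta$ be actions of a finite group $G$ on $\ZZ^d$, $d\geq1$. The following are equivalent:
\begin{itemize}
\item[(i)] $[\alpha]=[\beta]$;
\item[(ii)] $\alpha\otimes\lambda$ and $\beta\otimes\lambda$ are conjugate by a circuit, which may use inert ancillas;
\item[(iii)] $\alpha$ and $\beta$ are stably conjugate;
\item[(iv)] $\alpha$ and $\beta$ are blend equivalent.
\end{itemize}
Moreover, every element of $[BG,B\cQ]$ is the anomaly of an action.
\end{theorem}

\subsection{Proof of the classification}

Assume (i). Then there is $w:EG\to\cQ$ with $\beta(g)=w\,\alpha(g)\,{}^gw^{-1}$. By Lemma \ref{lem:glue}, $W=\Gamma w$ satisfies
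$$
\beta(g)=W\alpha(g)\,\lambda(g)W^{-1}\lambda(g)^{-1}.
$$
Place the controls on fresh qudits. Then $W$ is an ordinary QCA which conjugates $\alpha\otimes\lambda$ to $\beta\otimes\lambda$. So does the circuit $W\otimes W^{-1}$ of (\ref{eq:swap}), whose second factor acts on inert ancillas. This proves (ii).

Clearly (ii) implies (iii). It also implies (iv): conjugating $\alpha\otimes\lambda$ by the gates of the circuit which lie in $\HP_+$ gives a blend.

By (B), actions joined by a blend have the same anomaly. If $\sigma$ is on-site, then $\alpha$ stacked with the part of $\sigma$ in $\HP_+$ is a blend from $\alpha$ to $\alpha\otimes\sigma$. So stacking with on-site actions does not change the anomaly. Neither does conjugation. Hence each of (iii) and (iv) implies (i).

It remains to realize an arbitrary cocycle $c$. Put $V(g)=\Gamma c(g)$. By Lemma \ref{lem:glue}, $V(gh)=V(g)\,{}^gV(h)$. Therefore
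$$
\alpha(g)=V(g)\lambda(g)
$$
is an action, once the controls are placed on fresh qudits. We join $c$ to $\alpha$ by three cocycles on the $(d+2)$-skeleton of $EG$.

For a simplex $\vec h$ of this skeleton, give every cell the list $\vec h$. Let $\phi'$ equal $\phi$ outside $\HP_+$ and the identity on $\HP_+$. Define
$$
c_1(g)(\vec h)=\phi'_\sharp\,\bigl(c(g)\la\vec h\ra'\bigr),\qquad c_2(g)(\vec h)=\vec h^*V(g).
$$
By (\ref{eq:hom}) and (\ref{eq:nat}), $c_1$ is a cocycle, and clearly so is $c_2$. Far above the hyperplane $x_d=0$ there is only one cell, so $c_1$ agrees there with $c$. Far below it, $c_1$ agrees with $c_2$ by (\ref{eq:Gamma}).

Next write $\lambda=\lambda_-\otimes\lambda_+$, where $\lambda_+$ acts on the controls in $\HP_+$. Regard only the controls outside $\HP_+$ as qudits, and put new idle controls in their place. Then $V(g)\lambda_-(g)$ is an element of $\cQ(G)$. Since its product with $\lambda_+(g)$ is an action,
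$$
c_3(g)(\vec h)=\vec h^*\bigl(V(g)\lambda_-(g)\bigr)
$$
is a cocycle. It agrees with $c_2$ far above the hyperplane and with $\alpha$ far below it.

Four applications of (B) show that the maps defined by $c$ and $\alpha$ are homotopic on the $(d+2)$-skeleton of $BG$. Since $\pi_kB\cQ=0$ for $k>d+2$, they are homotopic. This completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Comparison with the QCA spectrum}

Ji and Yang \cite{JY1} define the unitary QCA spectrum $\mathbf{QCA}$ by group completion of the groupoid of spin systems under stacking. The base point component of its $(d+1)$st space is the plus construction $BQ^+$ with respect to the perfect subgroup $Q^c$. Thus
$$
\widetilde{\mathbf{QCA}}{}^{d+1}(BG)=[BG,BQ^+],
$$
and addition is induced by stacking. The class of an action is the composite $BG\to BQ\to BQ^+$ \cite{JY2}.

\begin{theorem}\label{thm:K}
For finite $G$ and $d\geq1$, this class is an isomorphism $\Act_d(G)\to\widetilde{\mathbf{QCA}}{}^{d+1}(BG)$.
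\end{theorem}

\begin{proof}
We first show, by induction on $d\geq0$, that $BQ\to B\cQ$ is an isomorphism on homology with coefficients in $\FF_p$, for every prime $p$.

For $d=0$ the homotopy fiber is $\cQ/Q=BU$, so it suffices to show that the discrete group $U$ is $\FF_p$-acyclic. Let $x\in H_k(U(n);\FF_p)$ with $k>0$. The inclusion $U(n)\to U(nm)$ is the diagonal into $U(n)^m$ followed by the block sum. By the K\"unneth formula, the diagonal image of $x$ is a sum over nonempty sets of at most $k$ slots, namely those carrying classes of positive degree. Permutations of blocks are inner automorphisms, so sets of equal size contribute equally to the block sum. The image of $x$ therefore has the form $\sum_{j=1}^k\binom mj y_j$. It vanishes when $m$ is a power of $p$ greater than $k$.

Let $d\geq1$. The swaps in the proof of Lemma \ref{lem:slab} conjugate any finite subset of $Q_\partial$ into $Q^{(d-1)}$, fixing the elements already there. So $Q^{(d-1)}\to Q_\partial$ is a homology isomorphism. By induction, $BQ_\partial\to B\cQ_\partial$ is a mod $p$ homology isomorphism. Consider the map of fibrations
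$$
\begin{array}{ccccc}
BQ_\partial&\longrightarrow&BQ_+&\longrightarrow&B(Q_+/Q_\partial)\\
\downarrow&&\downarrow&&\downarrow\\
B\cQ_\partial&\longrightarrow&B\cQ_+&\longrightarrow&B(\cQ_+/\cQ_\partial).
\end{array}
$$
Both total spaces are acyclic by Lemma \ref{lem:swindle}. The lower base is simply connected. The group $Q_+$ acts trivially on $H_*(Q_\partial)$, because a circuit acts on a finite subset of $Q_\partial$ in the same way as its truncation to a wide slab. Zeeman's comparison theorem \cite{Zeeman} now shows that the map of bases is a mod $p$ homology isomorphism.

We have $Q_+/Q_\partial=Q^c/Q_-$ with $Q_-$ acyclic, and $\cQ_+/\cQ_\partial=\cQ^c/\cQ_-$ with $\cQ_-$ contractible. Hence $BQ^c\to B\cQ^c$ is a mod $p$ homology isomorphism. These two spaces are the fibers of $BQ$ and $B\cQ$ over $BC_d$, so the Serre spectral sequence completes the induction.

Since $Q^c$ maps trivially to $\pi_1B\cQ=C_d$, our map factors through $\psi:BQ^+\to B\cQ$. This is a map between connected H-spaces which is an isomorphism on $\pi_1$ and on mod $p$ homology for all $p$. Its homotopy fiber $F$ is connected, with abelian fundamental group. Also, $F$ is nilpotent and $\pi_1B\cQ$ acts nilpotently on its homology \cite{MP}. So $F$ is $\FF_p$-acyclic for all $p$, and its homotopy groups are $\QQ$-vector spaces \cite{MP}. A finite group has no cohomology in positive degrees with such coefficients. By obstruction theory, $\psi$ induces a bijection $[BG,BQ^+]\to[BG,B\cQ]$, and Theorem \ref{thm:main} finishes the proof.
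\end{proof}

By Proposition \ref{prop:pi}, $\Act_d(G)$ is assembled from subquotients of the groups $H^{k+1}(G,C_{d-k})$, $0\leq k<d$, and $H^{d+2}(G,U(1))$. This is the list of obstructions anticipated in \cite{TLE} and derived in \cite{JY2}. For $d=1$ we recover the classification by $H^3(G,U(1))$ \cite{SS,Bols}.

\section{The anomaly indices in two dimensions}

\subsection{Completeness of the indices}

We recall the indices of \cite{KX}, writing ${}^\theta\kappa=\theta\kappa\theta^{-1}$ for QCAs. Let $\rho$ be an action on $\ZZ^2$. Since $C_2=0$, each $\rho(g)$ is a circuit and has a truncation $\trho(g)\in Q_+$. Put
$$
\mu(g,h)=\trho(g)\trho(h)\trho(gh)^{-1}\in Q_\partial .
$$
The first index is $\nu(\rho)=[\ind\,\mu]\in H^2(G,\QQ_+)$, where $\ind$ is the GNVW index.

If $\nu(\rho)$ vanishes, choose $\trho$ so that $\ind\,\mu=1$. Write $\mu=\mu_L\mu_R$, with factors localized on the left and right halves of the boundary line. Choose local unitaries $u$ with
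$$
\Ad_{u(g,h,k)}=\mu_R(g,h)\,\mu_R(gh,k)\,\mu_R(g,hk)^{-1}\,{}^{\trho(g)}\!\mu_R(h,k)^{-1}.
$$
The second index is the class in $H^4(G,U(1))$ of
\begin{multline}\label{eq:tau}
\tau(g,h,k,l)=u(g,h,k)\cdot{}^{\trho(g)}\!\mu_R(h,k)\bigl(u(g,hk,l)\bigr)\cdot\trho(g)\bigl(u(h,k,l)\bigr)\\
\cdot{}^{\trho(g)\trho(h)}\!\mu_R(k,l)\bigl(u(g,h,kl)^{-1}\bigr)\cdot\eta\bigl(\mu_L(g,h),{}^{\mu_R(g,h)\trho(gh)}\!\mu_R(k,l)\bigr)\\
\cdot\mu_R(g,h)\bigl(u(gh,k,l)^{-1}\bigr).
\end{multline}
Here $\eta$ is the commutator pairing, a canonical local unitary implementing the commutator of a left-localized and a right-localized circuit. It is equivariant under conjugation by QCAs, is multiplicative under stacking, and equals $1$ when all gates commute.

We take from \cite[Sections 4, 6 and Appendix]{KX} that $\tau$ is a cocycle whose class is unchanged by the choices of $u$ and $\mu_R$, and by multiplying $\trho(g)$ by elements of $Q_\partial$ of index $1$; see also \cite{KS}. For finite $G$ there are no other choices, because ${\rm Hom}(G,\QQ_+)$ is trivial. Stacking with an on-site action, or conjugating all the data by a QCA, does not change (\ref{eq:tau}). So $\nu$ is a homomorphism on $\Act_2(G)$, and $[\tau]$ is a homomorphism on its kernel.

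\begin{theorem}\label{thm:2d}
For finite $G$, the index $\nu:\Act_2(G)\to H^2(G,\QQ_+)$ is a split surjection, and $[\tau]:\ker\nu\to H^4(G,U(1))$ is an isomorphism. Hence
$$
\Act_2(G)\cong H^2(G,\QQ_+)\times H^4(G,U(1)),
$$
and an action is on-siteable if and only if both indices vanish.
\end{theorem}

\begin{proof}
Here $\cQ=\cQ^c$ is weakly equivalent to $\cQ/\cQ_-=\cQ_+/\cQ_\partial$, and the anomaly of $\rho$ is represented by the homomorphism $\trho:G\to Q_+/Q_\partial$. Let $\cQ_\partial^c$ be the identity component of $\cQ_\partial$. The GNVW index gives an extension
$$
1\to\QQ_+\to\cQ_+/\cQ^c_\partial\to\cQ_+/\cQ_\partial\to1,
$$
which is central because $\cQ_+$ is connected. By Proposition \ref{prop:pi} and Lemma \ref{lem:swindle}, $B(\cQ_+/\cQ^c_\partial)$ is a $K(U(1),4)$. We obtain a fibration
\begin{equation}\label{eq:post}
K(U(1),4)\longrightarrow B\cQ\longrightarrow K=K(\QQ_+,2).
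\end{equation}
The image of $[\rho]$ in $[BG,K]$ is the class of the pulled-back extension, which is $\nu(\rho)$.

By Theorem \ref{thm:main} and (\ref{eq:post}), $\ker\nu$ has at most as many elements as the finite group $H^4(G,U(1))$. The example below shows that $[\tau]$ takes every value. So $[\tau]$ is bijective.

Since $\QQ_+$ is free abelian, the integral homology of $K$ is free and concentrated in even degrees. Hence $H^5(K,U(1))=0$, and (\ref{eq:post}) has a section $\sigma$. The two maps $K\times K\to B\cQ$ given by $\sigma(x+y)$ and by stacking $\sigma(x)$ with $\sigma(y)$ differ by a class in $H^4(K\times K,U(1))$. This class lifts to real coefficients, so its pullback along any map from $BG$ vanishes. Thus $\sigma$ induces a homomorphism $H^2(G,\QQ_+)\to\Act_2(G)$ which splits $\nu$.
\end{proof}

The counting argument applies to any invariant which takes all values on the example below. In particular it applies to the degree-4 index of \cite{KS}, which is additive and is defined also when $\nu$ is nontrivial. So the pair of indices defined there is complete as well.

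\subsection{An example}

The following are the standard boundary actions of group cohomology models \cite{CGLW,EN}. Let $\omega:G^5\to U(1)$ be a homogeneous 4-cocycle, invariant under left multiplication. Put $\CC[G]$ at every site. Triangulate the plane by cutting each square along a diagonal, and order the vertices lexicographically. For a simplicial $k$-chain $Z$ with bounded coefficients, let
$$
D(h_0,\ldots,h_{3-k};Z)=\prod_{\Delta=[x_0\cdots x_k]}\omega(h_0,\ldots,h_{3-k},s_{x_0},\ldots,s_{x_k})^{Z(\Delta)} .
$$
This is a circuit of diagonal gates. If $Z$ is the fundamental cycle of the plane, then
$$
\rho_\omega(g)=D(1,g;Z)\,\lambda(g)
$$
is an action. We check in the Appendix that $\nu(\rho_\omega)$ vanishes and $[\tau]=[\omega]^{\pm1}$, with a sign fixed by orientation conventions. By Theorem \ref{thm:2d}, every 2d action with vanishing $\nu$ is stably conjugate to one of the $\rho_\omega$.

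\section{The size of the ancillas}

The swindle of Lemma \ref{lem:swindle} uses local dimensions which grow at infinity. We now remove this growth in two cases. An action is \emph{periodic} if it and its spin system are invariant under a finite-index group of translations.

\begin{theorem}\label{thm:bounded}
Let $\alpha,\beta$ be actions of a finite group with the same anomaly.
\begin{itemize}
\item[(a)] If $d=2$ and both act by circuits on bounded spin systems, then $\alpha\otimes\lambda$ and $\beta\otimes\lambda$ are conjugate by a circuit on a bounded spin system.
\item[(b)] If $d\geq1$ and both are periodic, then they become conjugate by a periodic circuit after stacking with periodic on-site actions. In particular the ancillas are bounded. The period may increase.
\end{itemize}
\end{theorem}

\subsection{Two dimensions}

For a set $I$, let $\cB^{(d)}_I$ be the simplicial group of $I$-indexed families of simplices of $\cQ^{(d)}$ which have a common range and live on a common bounded spin system. Lemma \ref{lem:slab} holds for $\cB_I^{(d)}$, with the same proof.

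\begin{lemma}\label{lem:bounded}
For $k\geq\max(0,d-1)$, the map $\pi_k\cB^{(d)}_I\to\prod_I\pi_k\cQ^{(d)}$ is injective. Its image contains every family which takes finitely many values, and it is surjective if $k\geq d$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$, $\cB_I^{(0)}$ is an increasing union of the groups $\prod_I EU(n)/U(1)$, and the claim is clear. For $d=1$ and $k=0$, injectivity follows from the uniform form of the GNVW theorem recalled in Section 2, and shifts realize all indices. So let $d,k\geq1$.

For a multiple $L$ of $3$, consider the slabs
$$
P_n=\{nL-L/3\leq x_d\leq(n+1)L+L/3\},\qquad J_n=P_{n-1}\cap P_n .
$$
Let $\cE\subset\cB^{(d)}_I$ consist of the products over even $n$ of elements supported on $P_n$. Define $\cO$ in the same way for odd $n$. Then $\cE\cap\cO$ consists of the products over all $n$ of elements supported on $J_n$. By (\ref{eq:trunc}), any sphere of range $r$ lies in the simplicial set $\cE\cO$ when $L>6r$.

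Put $M_k=\pi_k\cB^{(d-1)}_{I\times\ZZ}$. By Lemma \ref{lem:slab}, both $\pi_k(\cE\cap\cO)$ and $\pi_k\cE\times\pi_k\cO$ are identified with $M_k$. The principal fibration $\cE\times\cO\to\cE\cO$, $(E,O)\mapsto EO^{-1}$, has structure group $\cE\cap\cO$. It gives an exact sequence
$$
M_k\xrightarrow{\ f\ }M_k\longrightarrow\pi_k(\cE\cO)\xrightarrow{\ \partial\ }M_{k-1}\xrightarrow{\ f\ }M_{k-1}.
$$
By induction, $M_k$ is the full product $\prod_{I\times\ZZ}\pi_k\cQ^{(d-1)}$, and $M_{k-1}$ embeds in the corresponding product. Since $P_n$ contains $J_n$ and $J_{n+1}$, we have $f(a)_{i,n}=a_{i,n}+a_{i,n+1}$. So $f$ is onto in degree $k$. Therefore $\partial$ has trivial kernel, and its image consists of the elements of $M_{k-1}$ of the form $a_{i,n}=(-1)^nb_i$.

To identify $b_i$, split the products $E$ and $O$ according to the sign of $n$. The map
$$
(E,O)\mapsto\bigl(E_{\geq0}\,O_{>0}^{-1},\ O_{<0}\,E_{<0}^{-1}\bigr),
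$$
evaluated at $i$, is a map from our principal fibration to (\ref{eq:MV}). On bases it is the inclusion, and on structure groups it keeps the factor supported on $J_0$. So $b_i$ is the image of the given class in $\pi_k\cQ^{(d)}\cong\pi_{k-1}\cQ^{(d-1)}$.

If all $b_i$ vanish, the class is trivial already in $\cE\cO$. This proves injectivity. Conversely, if $(b_i)$ takes finitely many values, or if $k\geq d$, then $((-1)^nb_i)$ lies in $M_{k-1}$ by induction. It is killed by $f$, so it comes from a class in $\pi_k(\cE\cO)$, and that class maps to $(b_i)$.
\end{proof}

Take $d=2$ and let $I$ be a point. By the lemma, the identity component $\cB^c$ of the bounded group is weakly equivalent to $\cQ$. The actions in Theorem \ref{thm:bounded}(a) take values in $\cB^c$, so their principal $\cB^c$-bundles are isomorphic. Thus the map $w$ in the proof of Theorem \ref{thm:main} can be chosen with values in $\cB^c$. Gluing adds no qudits, and (\ref{eq:swap}) only doubles the system. This proves (a).

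\subsection{Periodic actions}

Call an object \emph{$j$-periodic} if it is invariant under some nonzero translation along each of the first $j$ axes. Call an action \emph{$j$-trivial} if, after stacking with a $j$-periodic on-site action, it is conjugate to an on-site action by a circuit with $j$-periodic gates.

\begin{lemma}\label{lem:torsion}
Let $\gamma$ be a $j$-periodic action in any dimension $d\geq j\geq0$. For some $m\geq1$, the action $\gamma^{\otimes m}\otimes\lambda$ is conjugate to $1\otimes\lambda$ by a circuit with $j$-periodic gates.
\end{lemma}

\begin{proof}
Let $\cP\subset\cQ$ be the simplicial subgroup of $j$-periodic elements. As in Section 3, stacking induces addition on the homotopy groups of $B\cP$, and these groups are abelian. Suppose a based map $BG\to B\cP$ has been deformed to be constant on the $(k-1)$-skeleton, where $k\geq1$. The obstruction to deforming it to be constant on the $k$-skeleton lies in $H^k(G,\pi_kB\cP)$. It is additive under stacking and is killed by $|G|$.

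Hence the bundle of $\gamma^{\otimes m}$ is trivial on the $k$-skeleton for $m=|G|^k$. For large $k$, this gives a $\cP$-valued map $w$ on the whole skeleton used in Lemma \ref{lem:glue}. The cells are periodic, so $\Gamma w$ is $j$-periodic. We conclude with (\ref{eq:swap}) as before.
\end{proof}

Let $\alpha$ be periodic and on-siteable. By Theorem \ref{thm:main} it is $0$-trivial. We show that if it is $(j-1)$-trivial, then it is $j$-trivial.

Choose ancillas and a circuit which exhibit $(j-1)$-triviality. Let $L$ be an even multiple of the period of $\alpha$, much larger than all ranges. Keep the ancillas and the gates which lie in $0\leq x_j<L$, discard the others, and repeat with period $L$. Conjugation by the resulting circuit gives a $j$-periodic action $\alpha'$. It is on-site in a neighborhood of the hyperplanes $x_j\equiv L/2\pmod L$, and the width of this neighborhood exceeds its range. So $\alpha'$ preserves the slabs between these hyperplanes, and is the product of the translates of one action $\gamma$ on a slab.

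Regard $\gamma$ as a $(j-1)$-periodic action in dimension $d-1$, and take $m$ from Lemma \ref{lem:torsion}. A block of $m$ consecutive slabs carries $\gamma^{\otimes m}$, and the lemma disentangles it by ancillas and gates inside the block. Repeating this with period $mL$ shows that $\alpha$ is $j$-trivial. By induction, $\alpha$ is $d$-trivial.

Finally, let $\alpha,\beta$ be as in Theorem \ref{thm:bounded}(b). Choose $m$ so that $\beta^{\otimes m}$ is $d$-trivial. Then $\alpha\otimes\beta^{\otimes(m-1)}$ is periodic and on-siteable, hence $d$-trivial. So $\alpha\otimes\beta^{\otimes m}$ is stably conjugate both to $\alpha$ and to $\beta$, by periodic ancillas and circuits. This proves (b). \qed

\section{Discussion}

We have shown that a finite symmetry of a spin system has no stable invariants other than its anomaly, and that all anomalies occur. The same answer is given by three definitions of the anomaly: by blends, by algebraic K-theory, and by controlled QCAs. In two dimensions it is also given by the explicit indices. Computing the answer for $d\geq3$ requires the groups $C_d$ and the Postnikov invariants of the QCA spectrum, which is known not to split \cite{Yang}.

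Finiteness of $G$ cannot be dropped. An action of $\ZZ$ generated by a circuit has trivial anomaly, but it is not on-siteable if the powers of the circuit have unbounded range \cite{TLE}. For $U(1)$ there are further obstructions tied to the finite dimension of the ancillas \cite{Gioia}.

Two limitations remain. First, for a nonperiodic action on a bounded spin system in dimension $d\geq3$, our ancillas are finite-dimensional at each site but may grow at infinity. We do not know whether this can be avoided. The proof of Lemma \ref{lem:bounded} points to the missing ingredient, a uniform bound on the circuits which trivialize stably trivial QCAs of given range and local dimension. Second, we have treated only unitary, strictly local symmetries of bosonic systems. Fermions, antiunitary symmetries and automorphisms with tails are not covered.

\appendix

\section{Some computations}

We compute the indices of $\rho_\omega$. Invariance of $\omega$ gives
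$$
{}^{\lambda(g)}\!D(h_0,\ldots,h_{3-k};Z)=D(gh_0,\ldots,gh_{3-k};Z).
$$
For a $k$-chain $Z$ with $k\geq1$ and $p=4-k$, the cocycle condition gives
\begin{equation}\label{eq:descent}
\prod_{i=0}^pD(h_0,\ldots,\widehat{h_i},\ldots,h_p;Z)^{(-1)^i}=D(h_0,\ldots,h_p;\partial Z)^{(-1)^p}.
\end{equation}
For the fundamental cycle the right side is $1$, so $\rho_\omega$ is an action.

Let $Z_+$ be the part of the fundamental cycle in $\HP_+$, and put $\trho(g)=D(1,g;Z_+)\lambda_+(g)$, where $\lambda_+$ acts on the sites of $\HP_+$. Then (\ref{eq:descent}) with $p=2$ gives
$$
\mu(g,h)=D(1,g,gh;\partial Z_+).
$$
This is a circuit on the boundary line, so $\nu$ vanishes.

Let $Z_R$ be the right half of $\partial Z_+$. Its boundary is $\epsilon$ times the origin, with $\epsilon=\pm1$. Take $\mu_R(g,h)=D(1,g,gh;Z_R)$. By (\ref{eq:descent}) with $p=3$, we may choose
$$
u(g,h,k)=\omega(1,g,gh,ghk,s_0)^\epsilon ,
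$$
where $s_0$ is the variable at the origin.

All gates of $\mu_L$, $\mu_R$ and their conjugates in (\ref{eq:tau}) are diagonal. So these circuits fix every $u$, and the factor $\eta$ equals $1$. Writing $(h_0,\ldots,h_4)=(1,g,gh,ghk,ghkl)$, we are left with
$$
\tau(g,h,k,l)=\prod_{i=0}^4\omega(h_0,\ldots,\widehat{h_i},\ldots,h_4,s_0)^{(-1)^i\epsilon}=\omega(h_0,\ldots,h_4)^\epsilon ,
$$
where the last step is again the cocycle condition. Hence $[\tau]=[\omega]^\epsilon$.

\end{document}
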